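\documentclass[oneside,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Y}{\mathcal{Y}_{CR}}
\newcommand{\EH}{\mathrm{EH}}
\newcommand{\Scal}{\mathbf{Scal}}
\newcommand{\Vol}{\mathbf{Vol}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title{The CR Yamabe invariant of Sasakian space forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{CR Yamabe invariant, Sasaki manifolds, Stein fillings}
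\subjclass[2020]{32V20 (primary), 53C25, 53C18, 32W20, 14E30}

\begin{document}

\begin{abstract}
We compute the supremum of the CR Yamabe energy over all strictly pseudoconvex CR structures on three families of closed manifolds of dimension at least five: lens spaces whose fundamental group has prime power order, Heisenberg nilmanifolds, and the standard circle bundles over compact ball quotients. In each case the standard structure is a maximiser, and in the last two cases every maximiser is standard. The competing structures need not have any symmetry, and their contact distribution is arbitrary. The proofs rest on a sharp upper bound for the CR Yamabe energy in terms of intersection numbers on a resolution of the Stein filling.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the largest value that the CR Yamabe energy can take on a given smooth manifold. Throughout, $M$ is a closed connected manifold of dimension $2n+1\geq5$ with an integrable, strictly pseudoconvex CR structure, and we write $N=n+1$. A positive contact form $\theta$ has a Tanaka--Webster scalar curvature $R_\theta$. The \emph{CR Einstein--Hilbert functional} and the \emph{CR Yamabe energy} are
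\[
\EH(\theta)=\frac{\Scal(\theta)}{\Vol(\theta)^{n/N}}
=\frac{\int_MR_\theta\,\theta\wedge d\theta^n}{\left(\int_M\theta\wedge d\theta^n\right)^{n/N}},
\qquad \Y(M)=\inf_\theta\EH(\theta).
\]
Jerison and Lee \cite{JL87,JL88} proved that $\Y(M)\leq\Y(S^{2n+1})=2\pi nN$, and that the infimum is attained when the inequality is strict. We define the \emph{CR Yamabe invariant} $\sigma_{CR}$ of a smooth manifold as the supremum of $\Y$ over all of its strictly pseudoconvex CR structures. If the contact distribution is kept fixed, one obtains the contact Yamabe invariant studied in \cite{Die21}.

There are now several ways of lowering the CR Yamabe energy \cite{ST25,LST26}. For instance, Legendre, Scarpa and T{\o}nnesen-Friedman \cite{LST26} make it negative on every toric contact manifold of Reeb type. It is harder to see what prevents it from being large. For torus-invariant structures with a fixed transversal complex structure, it is bounded above by invariants of test configurations, which relates the question to K-stability and to Sasaki metrics of constant scalar curvature \cite{LLS23,LLS25,LST26}. These bounds are proved on the K\"ahler quotient or on the moment polytope, so they do not apply to a general CR structure.

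We prove an upper bound that needs no symmetry, and we use it to compute $\sigma_{CR}$ for compact quotients of the three model geometries.

\subsection{Summary of results}

We begin with positive curvature.

\begin{theorem}\label{thm:lens}
Let $\Gamma\subset U(N)$ be a cyclic group acting freely on $S^{2n+1}$, whose order $m>1$ is a power of a prime $p$. If there is a continuous map $M\to S^{2n+1}/\Gamma$ of degree prime to $p$, then
\[
\Y(M)\leq 2\pi nN\,m^{-1/N}.
\]
\end{theorem}

For the other two geometries, let $X$ be either an abelian variety or a compact quotient of the unit ball by a torsion-free lattice, of complex dimension $n$. Let $L$ be an ample line bundle with $K_X\equiv cL$. Thus $c=0$ in the first case and $c>0$ in the second. Give $L$ a Hermitian metric whose curvature is a flat, respectively complex hyperbolic, K\"ahler form. We denote by $M(X,L)$ the unit circle bundle of $L^{-1}$, and call its CR structure \emph{standard}. For $c=0$ these are the Heisenberg nilmanifolds.

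\begin{theorem}\label{thm:nonpos}
If there is a continuous map $M\to M(X,L)$ of degree $d\neq0$, then
\[
\Y(M)\leq-2\pi n\,c\,\big(|d|\,L^n\big)^{1/N}.
\]
If equality holds, then $M$ is CR equivalent to a standard $M(X',L')$. Here $X'$ is an abelian variety if $c=0$, and a finite unramified cover of $X$ or of its complex conjugate if $c>0$.
\end{theorem}

The standard structures attain these bounds. For lens spaces this follows by lifting contact forms to the sphere. The connection form of $M(X,L)$ has curvature $-nc$ and volume $(2\pi)^NL^n$, and a contact form of constant non-positive curvature minimises $\EH$ by H\"older's inequality.

\begin{corollary}\label{cor:values}
With the above notation,
\[
\sigma_{CR}(S^{2n+1}/\Gamma)=2\pi nN\,|\Gamma|^{-1/N},\qquad
\sigma_{CR}\big(M(X,L)\big)=-2\pi n\,c\,(L^n)^{1/N}.
\]
The contact Yamabe invariants of the standard contact structures have the same values.
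\end{corollary}

In particular $\sigma_{CR}(\mathbb{RP}^{2n+1})=2^{-1/N}\Y(S^{2n+1})$. When $c>0$, every strictly pseudoconvex CR structure on the manifold $M(X,L)$ has negative energy. So the change of sign asked for in \cite{ST25}, and found in \cite{LST26} in the toric Fano case, cannot occur there.

\begin{remark}
The formula for projective space fails in dimension three. The Rossi spheres close to $S^3$ have energy $\Y(S^3)$, and the infimum is not attained \cite{CMY23}. Hence their antipodal quotients have energy strictly larger than $2^{-1/2}\Y(S^3)$.
\end{remark}

Both theorems come from the following estimate. The CR manifold $M$ bounds a normal Stein space $\Omega$. Consider a resolution of $\Omega$ with canonical class $K$ and reduced exceptional divisor $E=\sum E_i$ with simple normal crossings; see \S\ref{ss:models} for details. For $D=\sum d_iE_i$ put
\[
\bv(D)=D\cdot(-D)^n,\qquad \bs(D)=(K+E)\cdot(-D)^n.
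\]

\begin{theorem}\label{thm:bound}
If $-D$ is nef on every $E_i$, then
\[
\Y(M)\,\bv(D)^{n/N}\leq 2\pi n\,\bs(D).
\]
\end{theorem}

Equality holds for the circle bundle over any polarised manifold with a K\"ahler--Einstein metric, or with a K\"ahler metric of constant non-positive scalar curvature, when $D$ is the zero section; the energy of these bundles is computed in \cite[Theorem 1.1]{ST25}. Such a Sasaki manifold therefore maximises $\Y$ among all CR manifolds whose filling contains the same cone singularity.

To prove Theorem~\ref{thm:bound} we test $\EH$ on the forms $d^c\psi$, where $\psi$ approximates the pluricomplex Green function with poles along $D$. For Theorem~\ref{thm:lens} we pass to the $\Gamma$-cover and move a single pole towards a fixed point, so that the test forms become almost invariant. For Theorem~\ref{thm:nonpos} we show that the topology of $M$ forces the resolution to contain divisors that dominate $X$, and we then use the minimal model program to find a good choice of $D$.

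\subsection{Relation to other works and open problems}

The Riemannian counterparts of Corollary~\ref{cor:values} are the theorem of Schoen--Yau and Gromov--Lawson on tori \cite{SY79,GL80}, Schoen's conjectures on the Yamabe invariant of space forms \cite{Sch89}, the theorem of Bray and Neves on $\mathbb{RP}^3$ \cite{BN04}, and LeBrun's computation for complex surfaces \cite{LeB99}. We use neither spinors nor minimal hypersurfaces.

The closest precedent for Theorem~\ref{thm:bound} is the bound by test configurations of Lahdili, Legendre and Scarpa \cite{LLS25}. Its toric form is given in \cite[\S5]{LST26}, and it parallels an inequality of Inoue for Perelman's entropy \cite{Ino21}. The geometric mechanism behind our proof is the curvature negativity of Monge--Amp\`ere foliations \cite{Bur82}. We access it through the curvature formula of Li and Luk \cite{LL06} and a Bochner formula similar to one used in \cite{LW12}. The construction of Green functions on a blow-up appears in \cite{PS12}, and our approximation scheme is a variant of the Ricci iteration \cite{Rub08}.

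Lemma~\ref{lem:green} uses Demailly's approximation \cite{Dem92}, and is related to the work of Rashkovskii and Thomas on colliding poles \cite{RT14}. The approximation in Lemma~\ref{lem:fujita} is a local form of the special Fujita approximation conjectured by Chi Li and recently obtained by Trusiani \cite{Tru26}. We give a different proof, based on \cite{BCHM10}.

We do not treat the equality case of Theorem~\ref{thm:lens}, nor the other spherical space forms. The hypothesis on $\Gamma$ is used to produce a fixed point and an invariant arc through it, and we do not know whether it can be removed.

\section{Stein fillings and their level sets}

\subsection{Fillings and their resolutions, a quick review}\label{ss:models}

Since $n\geq2$, the CR manifold $M$ is embeddable \cite{BdM75}. It bounds a unique normal Stein space $\Omega$, which has finitely many singular points \cite{HL75}. By \cite{Ohs84,Lem95}, $\overline\Omega$ is a smoothly bounded domain, with a Stein neighbourhood, in a normal projective variety $Z$ of dimension $N$. We may assume that $Z$ is smooth outside $\Omega$. We fix a strictly plurisubharmonic (psh) defining function $\rho$ of $\Omega$. We put $d^c=\frac i2(\bar\partial-\partial)$, so that $dd^c=i\partial\bar\partial$.

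Let $\pi\colon V\to Z$ be a birational morphism from a projective manifold. Suppose that $\pi$ is an isomorphism outside a finite subset of $\Omega$, whose preimage is a simple normal crossing divisor $E=\sum E_i$. A real combination $D$ of the $E_i$ is called \emph{exceptional}. It is \emph{anti-nef}, respectively \emph{anti-ample}, if $-D$ is nef, respectively ample, on every $E_i$. By the negativity lemma \cite[Lemma 3.39]{KM98}, anti-nef divisors are effective, and anti-ample ones have positive coefficients.

We call $V$ a \emph{model} if it has an anti-ample divisor. Models exist by Hironaka's theorem, and every projective modification of a model over a finite subset of $\Omega$ is dominated by a model. We write $W=\pi^{-1}(\overline\Omega)$, and we omit pull-backs of divisors from the notation.

\begin{definition}
Let $D=\sum d_iE_i$ be an anti-ample $\mathbb Q$-divisor. A \emph{potential} for $D$ is a smooth function $\psi$ on $W\setminus E$ with the following properties. It vanishes on $M$. It differs locally from $\sum d_i\log|z_i|^2$ by a smooth function, where $z_i$ is an equation of $E_i$. The form $dd^c\psi$ extends to a K\"ahler form $\omega$ on $W$.
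\end{definition}

Potentials exist: take $\log|s_D|^2+C\rho$ with $C$ large, for a metric on $\mathcal O(D)$ that is negatively curved near $E$ and has $|s_D|=1$ near $M$. A potential is negative in the interior $W^\circ$. By the Hopf lemma, $\theta=d^c\psi$ restricts to a positive contact form on $M$. The form $\omega$ represents $-2\pi c_1(D)$, and the Poincar\'e--Lelong formula gives
\begin{equation}\label{eq:PL}
\int_M\theta\wedge\Theta=\int_W\omega\wedge\Theta+2\pi\int_D\Theta
\end{equation}
for every smooth closed $(n,n)$-form $\Theta$ on $W$.

\subsection{The Tanaka--Webster curvature of a level set}

Let $\psi$ be a smooth strictly psh function. Put $\omega=dd^c\psi$, $\theta=d^c\psi$ and $\Delta=\tr_\omega dd^c$. Let $\xi$ be the $(1,0)$-gradient of $\psi$, and let $q=|\xi|^2$. Then
\begin{equation}\label{eq:q}
N\,d\psi\wedge\theta\wedge\omega^n=q\,\omega^N.
\end{equation}
Consider a regular level set $\{\psi=t\}$, and put $Q=q-(\psi-t)$. In local coordinates, $J=Q\det(\psi_{k\bar l})$ is the Fefferman determinant of the defining function $\psi-t$. The formula of Li and Luk \cite{LL06} says that the Tanaka--Webster Ricci form of $\theta$ is the restriction of $-dd^c\log J+Nq^{-1}\omega$ to the contact distribution. Hence, on the level set,
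\begin{equation}\label{eq:LL}
\tfrac1nR_\theta\,\theta\wedge\omega^n=(\Ric\omega-dd^c\log Q)\wedge\theta\wedge\omega^{n-1}+Nq^{-1}\theta\wedge\omega^n.
\end{equation}

Write $\psi_{kl}$ for the $(2,0)$-part of the covariant Hessian in a unitary frame. Since $\psi_{k\bar l}=\delta_{kl}$, differentiation and the Bochner formula give
\begin{equation}\label{eq:bochner}
q_k=\psi_k+\sum_l\psi_{kl}\psi_{\bar l},\qquad
\Delta q=N+\sum_{k,l}|\psi_{kl}|^2+\Ric(\xi,\bar\xi).
\end{equation}

\begin{lemma}\label{lem:bochner}
Where $\psi\leq0$ and $Q=q-\psi>0$, we have $\Delta\log Q\geq Q^{-1}\Ric(\xi,\bar\xi)$.
\end{lemma}

\begin{proof}
By \eqref{eq:bochner}, $\Delta Q=\sum|\psi_{kl}|^2+\Ric(\xi,\bar\xi)$ and $|\partial Q|^2\leq q\sum|\psi_{kl}|^2\leq Q\sum|\psi_{kl}|^2$.
\end{proof}

\section{The CR Yamabe energy and exceptional divisors}

This section proves Theorem~\ref{thm:bound}. We first estimate the total scalar curvature for an arbitrary potential, and then choose potentials for which the error terms vanish in the limit.

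\begin{lemma}\label{lem:total}
Let $\psi$ be a potential for $D$, and let $\alpha\geq0$ be a smooth $(1,1)$-form on $W$ with $\Ric\omega\leq\alpha$. Then
\[
\tfrac1n\Scal(\theta)\leq(2\pi)^N\bs(D)+\int_W\alpha\wedge\omega^n+N\int_Mq^{-1}\theta\wedge\omega^n.
\]
\end{lemma}

\begin{proof}
The function $Q=q-\psi$ is positive on $W\setminus E$. Integrating \eqref{eq:LL} over $M$ and using Stokes' theorem, we get
\begin{equation}\label{eq:three}
\tfrac1n\Scal(\theta)=\int_M\theta\wedge\Ric\omega\wedge\omega^{n-1}-\int_Md^c\log Q\wedge\omega^n+N\int_Mq^{-1}\theta\wedge\omega^n.
\end{equation}
By \eqref{eq:PL}, the first term equals $\int_W\Ric\omega\wedge\omega^n+(2\pi)^NK_V\cdot(-D)^n$.

For the second term, let $s$ be the canonical section of $\mathcal O(E)$. Choose a metric with $|s|=1$ near $M$, and let $\beta$ be its curvature. Then $dd^c\log|s|^2=-\beta$ off $E$, and $\int_W\beta\wedge\omega^n=(2\pi)^NE\cdot(-D)^n$.

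The form $\partial\psi$ has simple poles along $E$, so $|s|^2Q$ is bounded. For $\varepsilon>0$, the function $u=\log Q+(1+\varepsilon)\log|s|^2$ therefore tends to $-\infty$ along $E$. Let $l<\min_Mu$ be a regular value of $u$. The form $d^cu\wedge\omega^n$ is positive on the boundary of $\{u<l\}$. Hence Stokes' theorem and Lemma~\ref{lem:bochner} give
\[
\int_Md^c\log Q\wedge\omega^n\geq\int_{\{u\geq l\}}dd^cu\wedge\omega^n
\geq\int_{\{u\geq l\}}\Big(\frac{\Ric(\xi,\bar\xi)}{NQ}\,\omega^N-(1+\varepsilon)\beta\wedge\omega^n\Big).
\]
The last integrand is bounded, because $|\xi|^2\leq Q$. Let $l\to-\infty$ and $\varepsilon\to0$. The first two terms of \eqref{eq:three} are then together at most
\[
(2\pi)^N\bs(D)+\frac1N\int_W\Big(\tr_\omega\Ric\omega-\frac{\Ric(\xi,\bar\xi)}Q\Big)\omega^N.
\]
On semipositive forms, the linear functional $\chi\mapsto\tr_\omega\chi-\chi(\xi,\bar\xi)/Q$ lies between $0$ and $\tr_\omega\chi$. So the bracket is at most $\tr_\omega\alpha$, which proves the lemma.
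\end{proof}

\begin{proposition}\label{prop:test}
Every anti-ample $\mathbb Q$-divisor $D\neq0$ has a sequence of potentials $\psi_k$ such that $\omega_k^N\to0$ uniformly on $W$, and
\[
\Vol(\theta_k)\to(2\pi)^N\bv(D),\qquad\limsup_k\Scal(\theta_k)\leq n(2\pi)^N\bs(D).
\]
\end{proposition}

\begin{proof}
Fix a potential $\psi_0$, and a constant $A>0$ with $\Ric\omega_0\leq A\omega_0$. For a smooth function $0<F\leq1$ on $W$, consider the Dirichlet problem
\[
(\omega_0+dd^c\varphi)^N=F\omega_0^N,\qquad\omega_0+dd^c\varphi>0,\qquad\varphi|_M=0.
\]
The zero function is a subsolution, so there is a unique solution $\varphi\in C^\infty(W)$ \cite{Gua98,Bou12}. By the comparison principle, decreasing $F$ increases $\varphi$.

Starting from $\varphi_0=0$, let $\varphi_k$ be the solution for $F=k^{-1}e^{-A\varphi_{k-1}}$. By induction, $0\leq\varphi_{k-1}\leq\varphi_k$. The potentials $\psi_k=\psi_0+\varphi_k$ satisfy
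\[
\omega_k^N\leq k^{-1}\omega_0^N,\qquad
\Ric\omega_k=\Ric\omega_0+A(\omega_{k-1}-\omega_0)\leq A\omega_{k-1}.
\]
The limit of the volumes follows from \eqref{eq:PL}.

Let $h$ solve $\Delta_{\omega_0}h=-N$ with $h|_M=0$. The maximum principle gives $\varphi_k\leq h$. The function $\psi_0+h$ is $\omega_0$-harmonic off $E$, vanishes on $M$, and tends to $-\infty$ along $E$. By the Hopf lemma its outward derivative is positive on $M$. Therefore $d\psi_k=a_k\,d\psi_0$ along $M$, where
\[
1\geq a_{k-1}\geq a_k\geq a>0
\]
for some constant $a$.

We apply Lemma~\ref{lem:total} to $\psi_k$ with $\alpha=A\omega_{k-1}$. By \eqref{eq:q}, we have $q_k\omega_k^N=a_k^{n+2}q_0\omega_0^N$ along $M$. So $q_k^{-1}\to0$ uniformly on $M$, and the boundary error term tends to zero. For the other error term, two applications of \eqref{eq:PL} with $\Theta=\omega_k^n$ give
\[
\int_W\omega_{k-1}\wedge\omega_k^n=\int_W\omega_k^N+\int_M(a_{k-1}-a_k)\,a_k^n\,\theta_0\wedge d\theta_0^n.
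\]
This tends to zero by dominated convergence, since the sequence $a_k$ is monotone.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:bound}.}\quad If $D$ is rational and anti-ample, pass to the limit in the inequality $\Y(M)\Vol(\theta_k)^{n/N}\leq\Scal(\theta_k)$. Every anti-nef divisor is a limit of such divisors. \qed

\section{Lens spaces}

We now prove Theorem~\ref{thm:lens}. The main point is that the Green function with one pole has a limit near $M$ when the pole moves along an analytic arc, even if the arc ends on $E$.

\subsection{Green functions with a moving pole}

Fix a model and a K\"ahler metric on it. Let $t\mapsto y_t$ be a holomorphic map from a disc centred at $0$ to $W^\circ$, with $y_t\notin E$ for $t\neq0$. For $t\neq0$, call a psh function $u\leq0$ on $W^\circ$ a \emph{competitor} if $u\leq\log|z-y_t|^2+O(1)$ near $y_t$. Let $\G_t$ be the supremum of all competitors. In a fixed coordinate ball around $y_0$, the Schwarz lemma gives $\G_t\leq\log|z-y_t|^2+C$, uniformly for small $t$. In particular $\G_t$ is itself a competitor.

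\begin{lemma}\label{lem:green}
There are a collar $U$ of $M$ and a constant $C$ such that
\begin{equation}\label{eq:barrier}
C\rho\leq\G_t\leq C^{-1}\rho\quad\text{on }U
\end{equation}
for all small $t\neq0$. Moreover, $\G_t/\G_{t'}\to1$ uniformly on $U\setminus M$ as $t,t'\to0$.
\end{lemma}

\begin{proof}
Choose $b>0$ such that $\{\rho\geq-3b\}$ is a collar avoiding $E$ and $y_0$. Put $U=\{\rho\geq-2b\}$ and $\Sigma=\{-2b\leq\rho\leq-b\}$.

The Schwarz bound shows that $\G_t\leq-1$ on a fixed small ball around $y_0$. Comparison with the harmonic function equal to $-1$ on the boundary of this ball and to $0$ on $M$ gives the upper bound in \eqref{eq:barrier}. For the lower bound, let $\Phi$ be a holomorphic embedding of $\overline\Omega$ in a Euclidean ball of diameter less than $1$, and put $v=\log|\Phi-\Phi(y_t)|^2$. For a large $C$ independent of $t$, we have $C\rho<v$ near $\{\rho=-3b\}$. Replacing $v$ by $\max(v,C\rho)$ on $\{\rho\geq-3b\}$ gives a competitor. This proves \eqref{eq:barrier}.

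Let $\mathcal H$ be the Hilbert space of $L^2$ holomorphic functions on $W^\circ$. Let $\mathcal H_{k,t}$ consist of those vanishing to order at least $k$ at $y_t$, and set
\[
\beta_{k,t}(z)=\sup\{|F(z)|^2:F\in\mathcal H_{k,t},\ \|F\|\leq1\}.
\]
We claim that for $0<\eta<b$ there is $C_\eta$, independent of $k$ and $t$, such that
\begin{equation}\label{eq:demailly}
\Big(1+\frac nk\Big)\G_t-\frac{C_\eta}k\leq\frac1k\log\beta_{k,t}\leq\G_t+C\eta+\frac{C_\eta}k\quad\text{on }\Sigma.
\end{equation}

Let $u$ be psh on $W^\circ$ and finite at $z\in\Sigma$. There is a holomorphic $F$ with $F(z)=1$ and $\int_W|F|^2e^{-u}\leq C_1e^{-u(z)}$, where $C_1$ is independent of $u$ and $z$. Indeed, the Ohsawa--Takegoshi theorem gives such a function on a coordinate ball of fixed radius. One makes it global by solving $\bar\partial$ on the weakly pseudoconvex K\"ahler manifold $W^\circ$, adding to the weight $u$ a cut-off of $N\log|\cdot-z|^2$ and a large multiple of a fixed potential. Take $u=(k+n)\G_t$. Integrability at $y_t$ forces $F\in\mathcal H_{k,t}$, which gives the lower bound in \eqref{eq:demailly}.

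Conversely, let $F\in\mathcal H_{k,t}$ have norm $1$. The mean value inequality gives $\log|F|^2\leq C_\eta$ on $\{\rho\leq-\eta/2\}$. By \eqref{eq:barrier}, the function $w=k^{-1}(\log|F|^2-C_\eta)-C\eta$ is at most $\G_t$ on $\{-\eta\leq\rho\leq-\eta/2\}$. Replacing $\G_t$ by $\max(w,\G_t)$ on $\{\rho<-\eta/2\}$ therefore gives a competitor. Hence $w\leq\G_t$ on $\Sigma$, and \eqref{eq:demailly} follows.

Now fix $k$. The space $\mathcal H_{k,t}$ is the common kernel of the functionals $F\mapsto\partial^IF(y_t)$, $|I|<k$. These are holomorphic in $t$, including at $t=0$. They are linearly independent for $t\neq0$, since $\Phi$ is an immersion at $y_t$. Their exterior product is a power of $t$ times a holomorphic multivector that does not vanish at $0$. Hence their span converges as $t\to0$, and the orthogonal projections onto $\mathcal H_{k,t}$ converge in operator norm.

It follows that $\beta_{k,t}$ converges uniformly on $\Sigma$ as $t\to0$. It is bounded away from zero by \eqref{eq:barrier} and \eqref{eq:demailly}. Taking $\eta$ small and then $k$ large in \eqref{eq:demailly}, we see that $\G_t$ converges uniformly on $\Sigma$.

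Given $\varepsilon>0$, we thus have $(1+\varepsilon)\G_t\leq\G_{t'}$ on $\Sigma$ for all small $t,t'$. Replacing $\G_{t'}$ by $\max(\G_{t'},(1+\varepsilon)\G_t)$ on $U$ gives a competitor. So the same inequality holds on all of $U$, and we conclude by symmetry.
\end{proof}

\subsection{Invariant test forms}

Let $M\to S^{2n+1}/\Gamma$ have degree $d$ prime to $p$. Pulling back the universal cover gives a $\Gamma$-cover $\widetilde M\to M$ and an equivariant map $\widetilde M\to S^{2n+1}$ of degree $d$. The manifold $\widetilde M$ is connected, because the index of the image of $\pi_1(M)$ in $\Gamma$ divides $d$. The action extends to the filling of $\widetilde M$, and lifts to a functorial resolution $W$ of this filling. We identify $\Gamma$ with the group of $m$-th roots of unity.

\begin{lemma}\label{lem:fixed}
The group $\Gamma$ has a fixed point in $W^\circ$.
\end{lemma}

\begin{proof}
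Extend the map $\widetilde M\to S^{2n+1}$ to an equivariant map from $W$ to the unit ball. Pull back the Bott class to get $\beta\in K_\Gamma(W,\widetilde M)$. Let $\chi\in R(\Gamma)$ be the equivariant index of the Dolbeault symbol of $W^\circ$, twisted by the compactly supported class $\beta$.

The Chern character of $\beta$ is $\pm d$ times the generator of $H^{2N}(W,\widetilde M)$, so $\chi(1)=\pm d$. If a generator $\zeta$ of $\Gamma$ had no fixed point, the localisation theorem \cite{AS68} would give $\chi(\zeta)=0$. But $\chi(\zeta)\equiv\chi(1)$ modulo $1-\zeta$ in $\mathbb Z[\zeta]$. Since $m$ is a power of $p$, an integer divisible by $1-\zeta$ is divisible by $p$. This contradicts the hypothesis on $d$.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:lens}.}\quad Near a fixed point, choose coordinates in which $\zeta$ acts by $(z_i)\mapsto(\zeta^{b_i}z_i)$, with integers $b_i\geq1$. For general constants $c_i$, the arc $y_t=(c_it^{b_i})$ avoids $E$ for small $t\neq0$. It satisfies $\zeta\cdot y_t=y_{\zeta t}$, so $\G_t\circ\zeta^{-1}=\G_{\zeta t}$. Given $\varepsilon>0$, Lemma~\ref{lem:green} lets us fix $t\neq0$ such that
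\begin{equation}\label{eq:almost}
\left|\frac{\G_t\circ\zeta}{\G_t}-1\right|\leq\varepsilon\quad\text{near }\widetilde M,\text{ for all }\zeta\in\Gamma.
\end{equation}

Blow up $y_t$, with exceptional divisor $F$. Then $\bv(F)=1$ and $\bs(F)=N$. On the new model choose an anti-ample $\mathbb Q$-divisor $H$, with a potential $\phi$. For a small rational $\delta>0$, let $\psi_k$ be the potentials given by Proposition~\ref{prop:test} for $D=F+\delta H$. We claim that, for large $k$,
\begin{equation}\label{eq:sandwich}
\G_t+2\delta\phi\leq\psi_k\leq\G_t.
\end{equation}
The second inequality holds because $\psi_k$ descends to a competitor. For the first, note that $\G_t+2\delta\phi-\psi_k$ is upper semicontinuous, vanishes on $\widetilde M$, and tends to $-\infty$ along the exceptional divisor. At a positive maximum, the smooth function $\psi_k-2\delta\phi$ would touch the psh function $\G_t$ from above, up to a constant. This would give $\omega_k\geq2\delta\,dd^c\phi$ at that point. That is impossible for large $k$, as $\omega_k^N\to0$ uniformly.

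By \eqref{eq:barrier}, the ratio $\phi/\G_t$ is bounded near $\widetilde M$. Take $\delta$ small and then $k$ large. By \eqref{eq:almost} and \eqref{eq:sandwich}, the contact form $\theta=\theta_k$ satisfies
\[
\left|\frac{\zeta^*\theta}\theta-1\right|\leq2\varepsilon,\qquad
|\Vol(\theta)-(2\pi)^N|\leq\varepsilon,\qquad
\Scal(\theta)\leq nN(2\pi)^N+\varepsilon.
\]

Write $\theta=u^{2/n}\theta_*$ with $\theta_*$ invariant. By \cite{JL87},
\[
\Scal(\theta)=\int_{\widetilde M}\Big(\big(2+\tfrac2n\big)|d_bu|^2+R_{\theta_*}u^2\Big)\theta_*\wedge d\theta_*^n.
\]
Let $\bar u^2$ be the average of $u^2$ over $\Gamma$. By the Cauchy--Schwarz inequality, $|d_b\bar u|^2$ is at most the average of $|d_bu|^2$. So the invariant form $\bar\theta=\bar u^{2/n}\theta_*$ has $\Scal(\bar\theta)\leq\Scal(\theta)$, while $\Vol(\bar\theta)=(2\pi)^N+O(\varepsilon)$. On passing to $M$, both integrals are divided by $m$. Hence $\Y(M)\leq2\pi nN\,m^{-1/N}+O(\varepsilon)$. \qed

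\section{Divisors that are not uniruled}\label{sec:mmp}

The divisors that topology provides need not be anti-nef. In this section we extend Theorem~\ref{thm:bound} so that it applies to them.

\subsection{Volumes of effective divisors}

We recall some facts from \cite{BFJ09,ELMNP09}. On a projective manifold of dimension $N$, the volume is a $C^1$ function on the big cone. Its differential at $\Lambda$ is $N\langle\Lambda^n\rangle$, where $\langle\Lambda^n\rangle$ is the positive intersection product. For a prime divisor $F$, the number $\langle\Lambda^n\rangle\cdot F$ is the restricted volume of $\Lambda$ along $F$. It is positive exactly when $F$ is not contained in the augmented base locus of $\Lambda$.

Suppose that $P_k\leq\Lambda$ are nef divisors on higher birational models. Then
\begin{equation}\label{eq:conv}
P_k^N\to\vol(\Lambda)\quad\Longrightarrow\quad P_k^n\cdot\alpha\to\langle\Lambda^n\rangle\cdot\alpha\ \text{ for every divisor class }\alpha.
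\end{equation}
Indeed, for ample $\alpha$ and real $u$ we have $\vol(\Lambda+u\alpha)\geq P_k^N+Nu\,P_k^n\cdot\alpha$; for $u<0$ this is Siu's inequality. Now let $k\to\infty$ and then $u\to0^\pm$.

Let $G=\sum g_jE_j$ be an effective exceptional divisor on a model $V$. Choose an anti-ample $\mathbb Q$-divisor $H\geq G$ such that $-H-K_V-E$ is $\pi$-ample. Then choose an ample divisor $B$ on $Z$ such that $B-3H$ is ample on $V$. Any anti-nef $D\leq3H$ on a higher model makes $B-D$ nef, as one checks separately on curves inside and outside the exceptional divisor. Define
\[
\bv(G)=B^N-\vol(B-G),\qquad\gamma=\langle(B-G)^n\rangle-B^n,\qquad m_j(G)=\gamma\cdot E_j.
\]
If $G$ is anti-nef, then $\gamma=(-G)^n$ and $\bv(G)$ has its previous meaning.

By Serre vanishing for $B-H$, we have
\[
\bv(G)=\lim_k\,N!\,k^{-N}\dim\big(\mathcal O_Z/\pi_*\mathcal O_V(-\lceil kG\rceil)\big).
\]
Thus $\bv$ is independent of $B$ and homogeneous of degree $N$. It is unchanged when $G$ is replaced by its strict transform on a higher model. It is positive for $G\neq0$, by Izumi's theorem \cite{Ree89}. Moreover,
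\begin{equation}\label{eq:euler}
\frac{\partial\bv}{\partial g_j}=Nm_j,\qquad\bv(G)=\sum_jg_jm_j,\qquad m_j=0\ \text{ if }g_j=0.
\end{equation}
The last assertion holds because $Z$ is normal: adding a positive multiple of such an $E_j$ to $B-G$ creates no new sections.

Suppose that $G$ is rational, and let $k\to\infty$ through factorials. The base locus of $|k(B-G)|$ lies in $E$. On a model that resolves the base ideal, write the moving part as $k(B-D_k)$. Then $D_k$ is anti-nef and $G\leq D_k\leq H$. By Fujita approximation, $(B-D_k)^N\to\vol(B-G)$. Let $\widetilde E_j$ be the strict transform of $E_j$. If $m_j>0$, then $E_j$ is not in the base locus for large $k$, and \cite[Theorem 2.13]{ELMNP09} gives
\begin{equation}\label{eq:restricted}
(-D_k)^n\cdot\widetilde E_j\to m_j.
\end{equation}

We also use the following consequence of \cite[Theorem 1.2]{BCHM10}. A klt pair on a model $V$ has a $\mathbb Q$-factorial minimal model $V\dashrightarrow V^{\min}$ over $Z$. This map extracts no divisors, and it is an isomorphism outside $E$. The divisors it contracts are uniruled, as are all divisors that are exceptional over a klt variety \cite{HM07}.

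\begin{lemma}\label{lem:fujita}
For rational $G$ we have $\Y(M)\,\bv(G)^{n/N}\leq2\pi n\,(K_V+E)\cdot\gamma$.
\end{lemma}

\begin{proof}
Put $\Lambda=B-G$, and let $0<t<1$. Perturbing some $D_k$, we find a model $V'$ over $V$ and an anti-ample $\mathbb Q$-divisor $D$ on $V'$ such that
\[
G\leq D\leq2H,\qquad(B-D)^N\geq\vol(\Lambda)-t^2.
\]
The divisor $A=K_{V'}+E'-(K_V+E)$ is exceptional over $V$. It is effective, since $(V,E)$ is log canonical. For $0\leq s\leq t$, consider the big divisor
\[
\Lambda_s=B-D+s(A-H)=s(K_{V'}+E')+\big(B-D-s(H+K_V+E)\big).
\]
The last bracket is ample over $Z$. So for rational $s>0$, the divisor $\Lambda_s/s$ is $\mathbb Q$-linearly equivalent over $Z$ to the log canonical divisor of a klt pair. Take its minimal model $V^{\min}$, and a model $V''$ that dominates $V'$ and $V^{\min}$. On $V''$ we have
\[
\Lambda_s=P+F,\qquad P=B-D',
\]
where $D'$ is anti-nef, $P$ is pulled back from $V^{\min}$, and $F\geq0$ is exceptional over $V^{\min}$.

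The negativity lemma over $V$ gives $P\leq\Lambda$. Since $B-D-sH$ is nef, the negativity lemma over $V^{\min}$ gives $P\geq B-D-sH$. Hence $D'\leq3H$ and $P$ is nef. It follows that $P^N=\vol(\Lambda_s)$. By \eqref{eq:conv}, $P^n$ and $\langle\Lambda_s^n\rangle$ agree on classes from $V'$.

As $B-H$ is nef,
\[
P^N\geq(B-D-sH)^N=\big(B-D+s(B-H)\big)^N-\big((1+s)^N-1\big)B^N\geq\vol(\Lambda)-O(t).
\]
So for any choice of $s=s(t)$, we have $\bv(D')\to\bv(G)$ as $t\to0$. By \eqref{eq:conv}, also $P^n\cdot\alpha\to\langle\Lambda^n\rangle\cdot\alpha$ for classes $\alpha$ on $V$.

We now choose $s$. Since $A$ is exceptional over $V$, we have $\vol(\Lambda_t)\leq\vol(\Lambda-tH)$. Therefore
\[
\frac{\vol(\Lambda_t)-\vol(\Lambda_0)}t\leq-N\langle\Lambda^n\rangle\cdot H+o(1).
\]
By the mean value theorem and continuity of the derivative, there is a rational $s\in(0,t)$ with $P^n\cdot(A-H)\leq-\langle\Lambda^n\rangle\cdot H+o(1)$. For this $s$ we obtain $P^n\cdot A\leq o(1)$.

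A divisor on $V''$ that is exceptional over $V'$ is exceptional over $V^{\min}$, so it has zero intersection with $P^n$. Using $(-D')^n=P^n-B^n$, we conclude that
\[
\bs(D')=(K_V+E)\cdot(P^n-B^n)+A\cdot P^n\leq(K_V+E)\cdot\gamma+o(1).
\]
Apply Theorem~\ref{thm:bound} to $D'$, and let $t\to0$.
\end{proof}

\begin{proposition}\label{prop:canonical}
Let $G=\sum_{j\in J}g_jE_j$, where $g_j>0$ and $E_j$ is not uniruled for each $j\in J$. Then
\[
\Y(M)\,\bv(G)^{n/N}\leq-2\pi n\sum_{j\in J}g_j\,\vol(K_{E_j})^{1/n}\,m_j(G)^{(n-1)/n}.
\]
\end{proposition}

\begin{proof}
By continuity we may assume that $G$ is rational. For a rational $0<\varepsilon<1$, let $V^{\min}$ be a minimal model of $(V,(1-\varepsilon)E)$ over $Z$. Denote push-forwards to $V^{\min}$ by a bar. Then $P=K_{V^{\min}}+(1-\varepsilon)\overline E$ is nef over $Z$, and no $E_j$ with $j\in J$ is contracted.

Let $S$ be the normalisation of $\overline E_j$, for $j\in J$. Since $B-H$ is ample on $V$, the divisor $-\overline H|_S$ is $\mathbb Q$-linearly equivalent to an effective divisor. The other components of $\overline H$ restrict to effective divisors, so the same is true of $-\overline E_j|_S$. By adjunction, $(K_{V^{\min}}+\overline E_j)|_S-K_S$ is effective. Thus $P|_S-K_S$ is $\mathbb Q$-linearly equivalent to an effective divisor, and
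\[
P^n\cdot\overline E_j\geq\vol(K_{E_j}).
\]

Replace $V$ by a higher model that dominates $V^{\min}$, and $G$ by its strict transform. This does not change $\bv(G)$, the numbers $m_j$ for $j\in J$, or $\vol(K_{E_j})$. Now $K_V+E-P$ is an exceptional divisor with coefficient $\varepsilon$ along each $E_j$, $j\in J$. By \eqref{eq:euler},
\[
(K_V+E)\cdot\gamma=P\cdot\gamma+\varepsilon\sum_{j\in J}m_j.
\]
By \eqref{eq:conv}, $P\cdot\gamma$ is the limit of $-P\cdot(-D_k)^{n-1}\cdot D_k$. Both $P$ and $-D_k$ are nef on each component of $D_k$. We keep only the components $\widetilde E_j$, $j\in J$, and apply the Khovanskii--Teissier inequality:
\[
P\cdot(-D_k)^{n-1}\cdot D_k\geq\sum_{j\in J}g_j\,\vol(K_{E_j})^{1/n}\big((-D_k)^n\cdot\widetilde E_j\big)^{(n-1)/n}.
\]
Use \eqref{eq:restricted} and Lemma~\ref{lem:fujita}, and let $\varepsilon\to0$.
\end{proof}

\subsection{Divisors of mixed sign}

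We now optimise over $G$.

\begin{proposition}\label{prop:mixed}
Let $T=\sum t_iE_i$ be an exceptional divisor with $T^N\neq0$, and let $c>0$. Suppose that for every $i$ one of the classes $\pm T|_{E_i}$ is nef, and that $\vol(K_{E_i})\geq c^n|T^n\cdot E_i|$. Then
\[
\Y(M)\leq-2\pi n\,c\,|T^N|^{1/N}.
\]
\end{proposition}

\begin{proof}
Put $\mu_i=|T^n\cdot E_i|$ and $J=\{j:\mu_j>0\}$. This set is not empty, and each $E_j$ with $j\in J$ is of general type.

Minimise $\bv(G)$ over the simplex of effective divisors $G=\sum_{j\in J}g_jE_j$ with $\sum\mu_jg_j=1$. At a minimum there is a multiplier $\lambda$ such that $m_j\geq\lambda\mu_j$ for $j\in J$, with equality when $g_j>0$. By \eqref{eq:euler}, $\lambda=\bv(G)>0$, and hence $g_j>0$ for all $j\in J$. Rescale $G$ so that $m_j=\mu_j$. Proposition~\ref{prop:canonical} gives
\[
\Y(M)\leq-2\pi n\,c\,\bv(G)^{1/N},\qquad\bv(G)=\sum_{j\in J}g_j\mu_j.
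\]
Since $|T^N|\leq\sum|t_j|\mu_j$, it remains to prove that $g_j\geq|t_j|$ for $j\in J$.

We first find an exceptional divisor $D$ on $V$ with two properties: its coefficient along $E_j$ is $g_j$ for $j\in J$, and each $-D|_{E_i}$ is pseudoeffective with volume at least $\mu_i$. Take a rational $G'$ close to $G$ with the same support, and let $D_k'$ be the push-forward to $V$ of its divisor $D_k$. The linear system $|k(B-D_k')|$ has no fixed component, so each $-D_k'|_{E_i}$ is pseudoeffective. For $j\in J$ and large $k$, the coefficient of $D_k'$ along $E_j$ is $g_j'$. Also $\vol(-D_k'|_{E_j})\geq(-D_k)^n\cdot\widetilde E_j$, since $D_k-D_k'$ is effective and exceptional over $V$. The divisors $D_k'$ stay in a bounded set. By \eqref{eq:restricted}, a limit as $k\to\infty$ and then $G'\to G$ is the required $D$.

Let $\alpha_i=\pm T|_{E_i}$ be nef, and let $C_i$ be the curve class $\alpha_i^{n-1}$ on $E_i$. The Khovanskii--Teissier inequality gives $-D\cdot C_i\geq\mu_i$. For $l\neq i$,
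\begin{equation}\label{eq:sym}
E_l\cdot C_i=|T^{n-1}\cdot E_i\cdot E_l|=E_i\cdot C_l\geq0.
\end{equation}
Put $|T|=\sum|t_l|E_l$. Given $i$, choose the sign for which the effective divisor $|T|\pm T$ does not contain $E_i$. By \eqref{eq:sym} we get $|T|\cdot C_i\geq-|T\cdot C_i|=-\mu_i$. So the divisor $U=|T|-D=\sum u_iE_i$ satisfies $U\cdot C_i\geq0$ for every $i$.

Let $H=\sum h_iE_i$ be anti-ample, and let $I=\{i:H\cdot C_i<0\}$. This set contains $J$. If $l\notin I$, then $C_l$ is a pseudoeffective curve class of degree zero, so it is numerically trivial. By \eqref{eq:sym}, $E_l\cdot C_i=0$ for $l\notin I$ and $i\in I$.

Let $\kappa$ be the maximum of $u_i/h_i$ over $I$, attained at the index $i$. Then $(\kappa H-U)\cdot C_i\geq0$, so $\kappa\,H\cdot C_i\geq0$. Hence $\kappa\leq0$, which says that $|t_j|\leq g_j$ for all $j\in J$.
\end{proof}

\section{Nilmanifolds and circle bundles over ball quotients}

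This last section proves Theorem~\ref{thm:nonpos}. We fix a map $f\colon M\to M(X,L)$ of degree $d\neq0$.

\subsection{The topology of the filling}

\begin{lemma}\label{lem:top}
On any model with $E\neq\emptyset$, the composition $M\to M(X,L)\to X$ extends to a continuous map $g\colon W\to X$. There is an exceptional divisor $T$ such that $c_1(T)=-g^*c_1(L)$ in $H^2(W,\mathbb R)$ and $|T^N|=|d|\,L^n$.
\end{lemma}

\begin{proof}
Let $\psi$ be a potential for an anti-ample divisor $H=\sum h_iE_i$. It is a proper strictly psh function $W\setminus E\to(-\infty,0]$. After a small perturbation it is a Morse function, with indices at most $N$. The indices of $-\psi$ are at least $N\geq3$, so $\pi_1(M)\to\pi_1(W\setminus E)$ is an isomorphism. Moreover, $W$ is obtained from arbitrarily small neighbourhoods of $E$ by attaching cells of dimension at most $N<2n$. Hence the classes $[E_i]$ span $H_{2n}(W,\mathbb R)$.

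We thus have a homomorphism $\pi_1(W\setminus E)\to\pi_1(X)$. We show that it kills the meridian of each $E_i$. Let $\ell_i$ be the translation length of the image of this meridian on the universal cover of $X$. The centraliser of a non-trivial element of $\pi_1(X)$ is a free abelian group of translations, either of $\mathbb C^n$ or of a geodesic axis. On this group the translation length is a norm.

Suppose that $\kappa=\max_i\ell_i/h_i$ is positive, and let it be attained at $j$. Let $C\subset E_j$ be a general complete intersection curve. Remove from $C$ small discs around its intersections with the other $E_i$. The normal circle bundle of $E_j$ over what remains embeds in $W\setminus E$. Its fibre is the meridian of $E_j$, and is central in its fundamental group. So this group maps into one of the centralisers just described.

In the first homology of the circle bundle, the meridians at the removed points add up to $-(E_j\cdot C)$ times the fibre; compare \cite{Mum61}. The triangle inequality gives
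\[
|E_j\cdot C|\,\ell_j\leq\sum_{i\neq j}(E_i\cdot C)\,\ell_i,
\]
and so $(\sum\ell_iE_i)\cdot C\geq0$. The divisor $\kappa H-\sum\ell_iE_i$ is effective and does not contain $E_j$. It follows that $\kappa\,H\cdot C\geq0$, which is false since $H$ is anti-ample.

So all meridians are killed, and the homomorphism factors through $\pi_1(W)$. As $X$ is aspherical, the extension $g$ exists.

The map $f$ is a unit section of $g^*L^{-1}$ over $M$. Extend it to a section of the disc bundle over $W$. This gives a map of degree $d$ from $(W,M)$ to the disc bundle of $L^{-1}$, relative to its boundary. The Thom class of that bundle restricts to $-c_1(L)$, and its $N$-th power has integral $(-1)^nL^n$. The pull-back of the Thom class to $H^2(W,M)\cong H_{2n}(W)$ is the required $T$.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:nonpos}, the inequality.}\quad Let $g$ and $T$ be as in Lemma~\ref{lem:top}. Then $|T^n\cdot E_i|=|\deg g|_{E_i}|\,L^n$. Since $T^N\neq0$, some $g|_{E_j}$ has non-zero degree.

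Suppose that $X$ is an abelian variety. Then some product of $2n$ classes in $H^1(E_j,\mathbb C)$ is non-zero. By the Hodge decomposition, $E_j$ has $n$ holomorphic $1$-forms with non-zero exterior product. So $E_j$ is not uniruled, and Proposition~\ref{prop:canonical} with $G=E_j$ gives $\Y(M)\leq0$.

Suppose that $X$ is a ball quotient. By the theorem of Eells and Sampson, each $g|_{E_i}$ is homotopic to a harmonic map. We use the following classification \cite{Siu80}, \cite[\S7]{CT89}. A harmonic map from a compact K\"ahler manifold to a ball quotient is holomorphic or antiholomorphic if its real rank exceeds two somewhere. If its maximal rank is two, it factors through a holomorphic map to a compact Riemann surface. If its rank is at most one, it pulls back every $2$-form to zero.

In each case one of the classes $\pm g^*c_1(L)$ is nef on $E_i$. If the degree of $g|_{E_i}$ is non-zero, the rank is $2n>2$. Then $E_i$ has a generically finite holomorphic map onto $X$ or its conjugate, and
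\[
\vol(K_{E_i})\geq|\deg g|_{E_i}|\,K_X^n=c^n\,|T^n\cdot E_i|.
\]
Proposition~\ref{prop:mixed} now gives the inequality. \qed

\subsection{The equality case}

We first show that a maximiser is Sasaki. The next lemma is a special case of the first variation of $\EH$ computed in \cite{ACMY24}. We derive it from \eqref{eq:LL}.

\begin{lemma}\label{lem:variation}
Let $\psi$ be a defining function of $\Omega$ that is strictly psh near $M$. Let $\theta_t$ be the restriction of $d^c\psi$ to $M_t=\{\psi=t\}$. If $R_{\theta_0}$ is constant, then $\frac d{dt}\EH(\theta_t)\leq0$ at $t=0$. If equality holds, then $\theta_0$ is Sasaki.
\end{lemma}

\begin{proof}
Put $r=1/q$, and use a unitary frame $e_\nu=\sqrt r\,\xi,\ e_1,\dots,e_n$. With Greek indices $\alpha,\beta$ running from $1$ to $n$, set
\[
b=\re\psi_{\nu\nu},\qquad w=\sum|\psi_{\alpha\nu}|^2,\qquad\tau=\sum|\psi_{\alpha\beta}|^2,\qquad S=\sum\Ric_{\alpha\bar\alpha}.
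\]
From \eqref{eq:bochner} we obtain
\[
\re\xi(\log q)=1+b,\qquad\sum|e_\alpha(\log q)|^2=rw,\qquad\Delta\log q=\Ric_{\nu\bar\nu}+r(n-2b+w+\tau).
\]
By \eqref{eq:LL}, the form $\frac1nR_{\theta_t}\theta\wedge\omega^n$ is the restriction to $M_t$ of
\[
\Xi=(\Ric\omega-dd^c\log q)\wedge\theta\wedge\omega^{n-1}+(n+2)\,r\,\theta\wedge\omega^n.
\]
Using \eqref{eq:q}, we find
\[
d\Xi=\Big(rS+r^2\big(n(N-b)-w-\tau\big)\Big)\,d\psi\wedge\theta\wedge\omega^n.
\]
On the other hand, integrating the term with $dd^c\log q$ by parts gives
\[
\int_MrR_{\theta_0}\,\theta\wedge\omega^n=n\int_Mr\,\Xi=\int_M\Big(rS+r^2\big(n(N-b)-w\big)\Big)\theta\wedge\omega^n.
\]
Hence, at $t=0$,
\[
\frac d{dt}\Scal(\theta_t)=n\int_M(rR_{\theta_0}-r^2\tau)\,\theta\wedge\omega^n,\qquad
\frac d{dt}\Vol(\theta_t)=N\int_Mr\,\theta\wedge\omega^n.
\]
For constant $R_{\theta_0}$, the derivative of $\EH$ is therefore $-n\Vol(\theta_0)^{-n/N}\int_Mr^2\tau\,\theta\wedge\omega^n$.

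The Reeb field of $\theta_0$ is $ir(\xi-\bar\xi)$. Its bracket with $\bar e_\beta$ lies in the complexified contact distribution, and has $e_\alpha$-component $-ir\overline{\psi_{\alpha\beta}}$. So if $\tau=0$ on $M$, the Reeb flow preserves the CR structure.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:nonpos}, the equality case.}\quad Assume that equality holds. By \cite{JL87} there is a contact form $\theta_0$ of unit volume with $R_{\theta_0}=\Y(M)\leq0$. Write $\theta_0=d^c\psi|_M$, with $\psi$ as in Lemma~\ref{lem:variation}.

Suppose that $\theta_0$ is not Sasaki. Then $\EH(\theta_t)=\Y(M)+\kappa|t|+O(t^2)$ for $t<0$, with $\kappa>0$. The linearisation of $u\mapsto R_{u^{2/n}\theta_0}$ at $u=1$ is $(2+\frac2n)\Delta_b-\frac2nR_{\theta_0}$, where $\Delta_b\geq0$ is the sublaplacian. It is invertible on functions of mean zero. So for a suitable function $v$, the form $(1+tv)^{2/n}\theta_t$ has constant curvature up to $O(t^2)$. This change affects $\EH$ only by $O(t^2)$, as $\theta_0$ is a minimiser.

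After normalising the volume to $1$, we get a contact form on $M_t$ whose curvature is everywhere greater than $\Y(M)$, for small $t<0$. It follows that $\Y(M_t)>\Y(M)$. We use here H\"older's inequality if $\Y(M)<0$, and the Folland--Stein inequality if $\Y(M)=0$. Since $M_t$ is diffeomorphic to $M$, this contradicts the inequality already proved. So $\theta_0$ is Sasaki.

The closure of its Reeb flow is a torus $\mathbb T$. Choose a circle in $\mathbb T$ generated by a nearby Reeb field. Then $M$ is the unit circle bundle of $(L')^{-1}$, for a polarised orbifold $(X',L')$ \cite{BG08}. Its filling is obtained from the disc bundle $W'$ by contracting the zero section $X'$.

Take a model such that $W$ dominates $W'$, and let $E_0$ be the strict transform of $X'$. All other $E_i$ are uniruled, because $W'$ has quotient singularities. So the divisor of non-zero degree found in the proof of the inequality is $E_0$, and $X'$ is not uniruled. The complexification of $\mathbb T$ is a linear algebraic group acting on $X'$, so it must act trivially. Hence $\mathbb T$ is a circle, and $\theta_0$ comes from an orbifold K\"ahler metric of constant scalar curvature on $X'$. With $K_{X'}$ the orbifold canonical class,
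\begin{equation}\label{eq:sasaki}
\Y(M)=-2\pi n\,\frac{K_{X'}\cdot(L')^{n-1}}{((L')^n)^{n/N}}.
\end{equation}

Let $c=0$. The $n$ holomorphic $1$-forms found on $E_0$ extend to the orbifold charts of $X'$ by Hartogs' theorem. Their exterior product is a non-zero section of $K_{X'}$. This bundle has degree zero by \eqref{eq:sasaki}, so the section vanishes nowhere. The isotropy groups fix a coframe, and so are trivial. Thus $X'$ is a parallelisable projective manifold, that is, an abelian variety. A scalar-flat K\"ahler metric on an abelian variety is flat.

Let $c>0$. The map $g|_{E_0}$ is homotopic to a holomorphic map onto $X$ or its conjugate; call this target $X^*$. Since $X^*$ contains no rational curves, the map descends to a holomorphic map $h\colon X'\to X^*$.

We have $\pi_1(W)\cong\pi_1(W')$ by \cite[Theorem 7.8]{Kol93}, so $g$ factors through $W'$ up to homotopy. Hence $T$ is numerically trivial over $W'$. By the negativity lemma it is the pull-back of $tX'$, for some real $t$. Therefore $|d|\,L^n=|t|^N(L')^n$ and $h^*K_{X^*}\equiv c|t|L'$.

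Write $K_{X'}=h^*K_{X^*}+F$, where $F\geq0$ is the ramification divisor in the orbifold charts. By \eqref{eq:sasaki},
\[
\Y(M)=-2\pi n\,c\,\big(|d|\,L^n\big)^{1/N}-2\pi n\,\frac{F\cdot(L')^{n-1}}{((L')^n)^{n/N}}.
\]
Equality in the theorem forces $F=0$. Then $h$ is a local biholomorphism in every chart, so $X'$ is a manifold and $h$ is an unramified covering. Finally, a K\"ahler metric of constant scalar curvature in a multiple of $c_1(K_{X'})$ is K\"ahler--Einstein. By uniqueness it is complex hyperbolic, so the CR structure of $M$ is standard. \qed

\end{document}
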